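\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{generic}{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CC}{\overline{\C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\chiinf}{\chi_{\inf}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\Per}{Per}
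\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\partn}[1]{{\smallskip \noindent \textbf{#1.}}}

\begin{document}
\title[Prime orbit theorems for rational maps]
{Prime orbit theorems for non-hyperbolic rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let~$f$ be a rational map of degree at least~$2$ that is not a power, Chebyshev or Latt{\`e}s map.
With no further hypothesis, we prove that the multipliers of period~$n$ of~$f$ obey a local limit theorem down to scales that are exponentially small in~$n$.
If~$f$ satisfies the Topological Collet-Eckmann condition, we prove that the number of repelling cycles with multiplier of modulus at most~$T$ is $\Li(T^\delta) + O(T^{\delta - \varepsilon})$, where~$\delta$ is the Hausdorff dimension of the Julia set.
In both results the arguments of the multipliers equidistribute with the same precision, unless the Julia set lies in a circle.
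\end{abstract}
\maketitle

\section{Introduction}
For a uniformly hyperbolic system, the thermodynamic formalism of Sinai, Ruelle and Bowen serves two purposes.
It produces equilibrium states with strong mixing properties, and it counts periodic orbits with a precision comparable to that of the prime number theorem~\cite{PP90,Dol98,PS98}.
For a rational map~$f$ acting on its Julia set~$J(f)$, the first half of this theory has been carried far beyond uniform hyperbolicity.
Recall that~$f$ satisfies the \emph{Topological Collet-Eckmann (TCE) condition} if the infimum~$\chiinf$ of the Lyapunov exponents of the invariant probability measures on~$J(f)$ is strictly positive~\cite{PRS03}.
Inoquio-Renteria and Rivera-Letelier~\cite{IR12} showed that for such a map every H{\"o}lder continuous potential is \emph{hyperbolic}: its pressure exceeds the supremum of its integrals against invariant probability measures.
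It follows that its equilibrium state is unique and exponentially mixing.
The potentials~$-t \ln|f'|$ were treated by Przytycki and Rivera-Letelier~\cite{PR07,PR11}.

Much less is known about the second half.
For \emph{uniformly hyperbolic} rational maps, Oh and Winter~\cite{OW17} counted cycles by the modulus and the argument of their multipliers, with a power saving, following work of Naud~\cite{Nau05}.
For the same class, Sharp and Stylianou~\cite{SS22} proved a local limit theorem for the multipliers of a given period, in windows that shrink subexponentially.
Li and Zheng~\cite{LZ24} proved prime orbit theorems for expanding Thurston maps and H{\"o}lder continuous weights, a class that does not contain~$\ln|f'|$.
For more general maps the available results concern the spatial distribution of periodic points~\cite{Lyu83,DDK25}, the average of their Lyapunov exponents~\cite{BDM08}, or the exponential growth rate of sums of powers of multipliers~\cite{PRS04,Prz25}.\footnote{We understand that Z.~Li and Rivera-Letelier have announced work on prime orbit theorems for TCE maps. We have not seen its statements or proofs.}

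In this paper we prove the theorem of Oh and Winter for every TCE map.
We also prove a sharper form of the theorem of Sharp and Stylianou with no hyperbolicity assumption at all.

We call~$f$ \emph{integrable} if it is conjugate to~$z^{\pm d}$, to a Chebyshev polynomial or its negative, or to a Latt{\`e}s map, see~\cite{Mil06}.
These maps have to be excluded, since for all but finitely many of their cycles the modulus of the multiplier depends only on the period.
We denote by~$\lambda(\cO)$ the multiplier of a cycle~$\cO$, by~$\lambda(p)$ that of the cycle of~$p$, and by~$\Per_n$ the set of repelling periodic points of minimal period~$n$.
If~$J(f)$ is contained in a circle, then the multipliers of repelling cycles are real.
In that case the only arc of~$\R/2\pi\Z$ that we call \emph{admissible} is the whole of~$\R/2\pi\Z$; otherwise every arc is admissible.
We write~$|A|$ for the length of an arc~$A$ divided by~$2\pi$, $|I|$ for the length of an interval~$I$, and $\Li(x) = \int_2^x dt/\ln t$.

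\begin{generic}[Main Theorem]
Let~$f$ be a rational map of degree~$d \ge 2$ that is not integrable, and let~$\chi$ be the Lyapunov exponent of its measure of maximal entropy.
Then there are~$\sigma > 0$ and~$\varepsilon > 0$ such that the following properties hold for every admissible arc~$A$, with implied constants that depend only on~$f$.
\begin{enumerate}
\item[1.]
For every~$n \ge 1$ and every interval~$I$ with~$|I| \le 1$,
\begin{multline*}
d^{-n} \# \{ p \in \Per_n : \ln|\lambda(p)| \in I, \ \arg \lambda(p) \in A \}
\\ =
\frac{|A|}{\sigma \sqrt{2\pi n}} \int_I \exp\left( - \frac{(x - n\chi)^2}{2 \sigma^2 n} \right) dx
+ O\left( \frac{|A| \, |I|}{n} + e^{-\varepsilon n} \right).
\end{multline*}
Moreover, $d^{-n} \# \{ p \in \Per_n : \arg\lambda(p) \in A \} = |A| + O(e^{-\varepsilon n})$.
\item[2.]
If~$f$ satisfies the TCE condition and~$\delta$ is the Hausdorff dimension of~$J(f)$, then as~$T \to +\infty$,
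\begin{multline*}
\# \{ \text{cycles } \cO \subset J(f) : |\lambda(\cO)| \le T, \ \arg\lambda(\cO) \in A \}
\\ =
|A| \Li(T^\delta) + O(T^{\delta - \varepsilon}).
\end{multline*}
\end{enumerate}
\end{generic}

Part~1 applies to maps with Cremer points, Siegel disks or Herman rings, and to infinitely renormalizable maps.
Given a large complex number~$w$, choose~$n$ with $|\ln|w| - n\chi| \le \chi$, and take~$I$ and~$A$ of length~$e^{-\varepsilon n/3}$ centered at~$\ln|w|$ and~$\arg w$.
The main term then dominates, and we obtain an analogue of the existence of primes in short intervals.

\begin{cor}
Let~$f$ be a rational map of degree at least~$2$ that is not integrable and whose Julia set is not contained in a circle.
Then there is~$\varepsilon > 0$ such that every~$w \in \C$ of sufficiently large modulus is within distance~$|w|^{1 - \varepsilon}$ of a multiplier of~$f$.
\end{cor}

This is a quantitative counterpart of the rigidity theorems of Zdunik~\cite{Zdu90} and of Eremenko and van Strien~\cite{EvS11}.

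Part~2 applies to every postcritically finite map and every Collet-Eckmann map that is not integrable.
It thus covers a set of non-hyperbolic maps of positive Lebesgue measure in each degree~\cite{Asp13}, almost every parameter in the boundary of the Mandelbrot set for the harmonic measure~\cite{GS00,Smi00}, and almost every real quadratic polynomial~\cite{AM05}.
Its proof also gives the following.

\begin{cor}\label{c:zeta}
Let~$f$ be a TCE map that is not integrable.
Then for some~$\varepsilon > 0$ the function
$\zeta(s) = \prod_{\cO \subset J(f)} (1 - |\lambda(\cO)|^{-s})^{-1}$
extends meromorphically to~$\Re s > \delta - \varepsilon$, where it has no zeros and its only pole is a simple one at~$s = \delta$.
\end{cor}

Let us describe the proof.
As in~\cite{IR12}, we work with systems of inverse branches of~$f$ and their generating series.
An \emph{Iterated Function System (IFS) generated by~$f$} consists of a univalent map $\iota : \D \to \CC$, a disk $X = \{ |x| \le \rho \}$ with~$\rho < 1$, a finite or countable family of holomorphic maps $\phi_a : \D \to X$ indexed by an alphabet~$\cA$, and integers~$m_a \ge 1$ such that $f^{m_a} \circ \iota \circ \phi_a = \iota$.
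For a word $w = a_1 \cdots a_k$ of length~$|w| = k$ we put
$$ \phi_w = \phi_{a_1} \circ \cdots \circ \phi_{a_k}, \qquad m_w = m_{a_1} + \cdots + m_{a_k}, \qquad r_w = |\phi_w'(0)|, $$
and denote by~$x_w$ the fixed point of~$\phi_w$.
Let~$\Lambda$ be the closure of the set of all the points~$x_w$, so that $\iota(\Lambda) \subset J(f)$.
The IFS is \emph{thick} if~$\iota(\Lambda)$ has non-empty interior in~$J(f)$.
It is \emph{normalized at $(s_0, u_0) \in \R^2$} if
$$ \cP(s, u) = \lim_{k \to +\infty} \frac{1}{k} \ln \sum_{|w| = k} e^{-u m_w} r_w^s $$
is finite near~$(s_0, u_0)$ and vanishes at this point.
For $s, u \in \C$ and~$\ell \in \Z$ put
$$ g_w(x) = e^{-u m_w} |\phi_w'(x)|^s e^{i \ell \arg \phi_w'(x)},
\qquad
Z_k(s, u, \ell) = \sum_{|w| = k} g_w(x_w). $$
We call $\xi = \Im s + i\ell$ the \emph{frequency}.
It is \emph{admissible} if~$\ell = 0$ or if~$J(f)$ is not contained in a circle.

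\begin{generic}[Key Lemma]
Consider a thick IFS, normalized at~$(s_0, u_0)$ and generated by a rational map of degree at least~$2$ that is not integrable.
\begin{enumerate}
\item[1.]
For every~$\tau_0 > 0$ there are $C, \varepsilon > 0$ such that
$$ |Z_k(s, u, \ell)| \le C (1 + |\xi|)^C e^{-\varepsilon k} $$
for all~$k \ge 1$, whenever $|\Re s - s_0| < \varepsilon$, $|\Re u - u_0| < \varepsilon$, and~$\xi$ is admissible with $|\xi| \ge \tau_0$.
\item[2.]
There are~$\varepsilon > 0$ and a holomorphic function~$E$ on a neighborhood of~$(s_0, u_0)$ in~$\C^2$, on which
$Z_k(s, u, 0) = E(s, u)^k + O(e^{-\varepsilon k})$ uniformly.
At~$(s_0, u_0)$ we have $E = 1$, $\partial_s E < 0$ and $\partial_u E < 0$.
\item[3.]
If~$s_0 = 0$ and~$\beta \in \R$ satisfies $|\sum_a e^{-(u_0 + i\beta) m_a}| < 1$, then $Z_k(s, u, 0)$ is exponentially small in~$k$, uniformly near $(0, u_0 + i\beta)$.
\end{enumerate}
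\end{generic}

The proof of part~1 uses the cones of Dolgopyat~\cite{Dol98} and a non-concentration property as in~\cite{OW17}.
The usual argument requires a doubling measure, which we do not have.
We replace it by a recurrence estimate for random words; substitutes of this kind were used for flows by Tsujii and Zhang~\cite{TZ23} and by Li and Pan~\cite{LP23}.

To apply the Key Lemma we need an IFS that sees almost every cycle of~$f$, and sees it exactly once.
This is more than is needed to bound the pressure from below, as in~\cite{IR12}, or to obtain stochastic laws, as in~\cite{SUZ15}.
For part~1 of the Main Theorem we construct such an IFS for an arbitrary rational map.
For part~2 we extract one from the induced map of~\cite{PR07} and estimate the cycles it misses.

\subsection{Organization}
In~\S\ref{s:prelim} we collect distortion estimates and two rigidity results.
In~\S\ref{s:counting} we state the existence of the two systems as Propositions~\ref{p:general} and~\ref{p:TCE}, and deduce the Main Theorem and Corollary~\ref{c:zeta} from them and from the Key Lemma.
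The Key Lemma is proved in~\S\ref{s:operators}, after the geometric preparation in~\S\ref{s:nonlinearity}.
The two systems are constructed in~\S\ref{s:construction}.

\section{Preliminaries}\label{s:prelim}
From now on~$f$ is a rational map of degree~$d \ge 2$.
The letters~$C$ and~$\varepsilon$ denote positive constants that may change from line to line, and~$\HD$ denotes Hausdorff dimension.

Consider an IFS generated by~$f$.
Each~$\phi_a$ is univalent and contracts the hyperbolic metric of~$\D$ by a factor~$\rho$.
By the Koebe Distortion Theorem there is~$K \ge 1$ such that for every word~$w$ and every~$x \in X$,
\begin{equation}\label{e:Koebe}
r_w \le \rho^{|w|}, \qquad
K^{-1} r_w \le |\phi_w'(x)| \le K r_w, \qquad
|\phi_w''(x)/\phi_w'(x)| \le K.
\end{equation}
Hence $\diam \phi_w(X) \le 2K r_w$ and $K^{-1} r_v r_w \le r_{vw} \le K r_v r_w$.
For the empty word we put~$r_w = 1$.
If the IFS is normalized at~$(s_0, u_0)$, then near this point~$\cP$ is convex, hence continuous, and
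\begin{equation}\label{e:sums}
C^{-1} e^{k \cP(s, u)} \le \sum_{|w| = k} e^{-u m_w} r_w^s \le C e^{k \cP(s, u)}.
\end{equation}
Since $x_{a w^k} \to \phi_a(x_w)$ as~$k \to +\infty$, we have $\phi_a(\Lambda) \subset \Lambda$.
Each neighborhood of a point of~$\Lambda$ contains a set~$\phi_w(X)$, where~$|w|$ can be any sufficiently large integer.
In particular, $\Lambda$ has no isolated points when the IFS is thick.

We use the following two results.
For the first, recall that~$f$ is integrable if one of its iterates is~\cite{Mil06}.

\begin{generic}[Ritt's Theorem~\cite{Rit22}]
Suppose that a non-constant meromorphic function~$\Phi$ on~$\C$ satisfies $f^m(\Phi(z)) = \Phi(\mu z)$, with~$m \ge 1$ and~$|\mu| > 1$.
If~$\Phi$ is periodic, then~$f$ is integrable.
\end{generic}

\begin{generic}[Circle Theorem~\cite{BE09,EvS11}]
If a non-empty relatively open subset of~$J(f)$ is contained in a smooth curve, then~$J(f)$ is contained in a circle.
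\end{generic}

\section{Counting cycles}\label{s:counting}
An IFS generated by~$f$ \emph{captures} a cycle~$\cO$ if $\iota(x_w) \in \cO$ for some word~$w$.
It is \emph{faithful} if for each captured cycle~$\cO$, the words with this property are exactly the powers of the cyclic rotations of a single word~$w$, and this word satisfies $m_w = \#\cO$.
Such a~$w$ is not a proper power, so it has~$|w|$ distinct rotations, and $\phi_w'(x_w) = \lambda(\cO)^{-1}$.
So for a faithful IFS, wherever the series converge absolutely,
\begin{equation}\label{e:eta}
\eta(s, u, \ell) := \sum_{k \ge 1} \frac{Z_k(s, u, \ell)}{k}
= \sum_{\cO \text{ captured}} \sum_{j \ge 1} \frac{1}{j}
\left( e^{-u \#\cO} |\lambda(\cO)|^{-s} e^{-i\ell \arg\lambda(\cO)} \right)^j.
\end{equation}

\begin{prop}\label{p:general}
Every rational map of degree~$d \ge 2$ generates a thick and faithful IFS that is normalized at~$(0, \ln d)$ and satisfies $\gcd \{ m_a : a \in \cA \} = 1$.
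\end{prop}

\begin{prop}\label{p:TCE}
Every TCE map with a critical point in its Julia set generates a thick and faithful IFS that is normalized at~$(\delta, 0)$ and has the following property.
For some $t \in (0, \delta)$, the sum of~$|\lambda(\cO)|^{-t}$ over the cycles in~$J(f)$ that are not captured is finite.
\end{prop}

For a smooth function~$G$ with compact support in $\R \times \R/2\pi\Z$, put
$\hG(s, \ell) = \frac{1}{2\pi} \iint G(x, \vartheta) e^{sx + i\ell\vartheta} \, dx \, d\vartheta$.
Then for every~$c \in \R$,
\begin{equation}\label{e:inversion}
G(x, \vartheta) = \frac{1}{2\pi} \sum_{\ell \in \Z} \int_\R \hG(c + ib, \ell) e^{-(c + ib)x - i\ell\vartheta} \, db.
\end{equation}
Given a bounded interval~$I$, an arc~$A$ and $h \in (0, 1)$, we choose smooth functions $0 \le G^- \le \mathbf{1}_{I \times A} \le G^+ \le 1$ that coincide outside the $h$-neighborhood of the boundary of~$I \times A$, and whose $C^N$~norms are~$O(h^{-N})$ for each~$N$.
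We call them the \emph{$h$-smoothings of~$I \times A$}.
When~$A$ is the whole circle we take them independent of~$\vartheta$.
Thus, if~$A$ is admissible, only admissible frequencies occur in~\eqref{e:inversion}.

\begin{proof}[Proof of part~1 of the Main Theorem]
Take the IFS given by Proposition~\ref{p:general}, and note that $\sum_a d^{-m_a} = 1$.
Let~$\Per_n^*$ be the set of fixed points of~$f^n$ whose cycle is captured, and put
$$ W_n(s, \ell) = \sum_{p \in \Per_n^*} |(f^n)'(p)|^{-s} e^{-i\ell \arg (f^n)'(p)}. $$
By~\eqref{e:eta}, we have $-\partial_u \eta(s, u, \ell) = \sum_{n \ge 1} W_n(s, \ell) e^{-nu}$.

\partn{Step 1}
Let $\tau_0 \in (0, 1)$, and let~$\xi = b + i\ell$ be admissible with $|\xi| \ge \tau_0$.
By part~1 of the Key Lemma, $\eta(ib, u, \ell)$ is a holomorphic function of~$e^{-u}$ on a disk of radius~$e^{\varepsilon}/d$, bounded by $C(1 + |\xi|)^C$.
By Cauchy's estimate, with constants depending on~$\tau_0$,
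\begin{equation}\label{e:high}
|W_n(ib, \ell)| \le C (1 + |\xi|)^C d^n e^{-\varepsilon n}.
\end{equation}

\partn{Step 2}
We now study $\eta(s, u, 0)$ near each point $(0, \ln d + i\beta)$ with~$\beta$ real.
If $|\sum_a d^{-m_a} e^{-i\beta m_a}| < 1$, it is holomorphic there by part~3 of the Key Lemma.
Otherwise $\omega = e^{-i\beta m_a}$ does not depend on~$a$, so $Z_k(s, u, 0) = \omega^k Z_k(s, u - i\beta, 0)$.
By part~2 of the Key Lemma, $\eta$ then differs from $-\ln(1 - \omega E(s, u - i\beta))$ by a holomorphic function.
This is singular only if~$\omega = 1$, which by the condition on the greatest common divisor means that $\beta \in 2\pi\Z$.

Define~$P(s)$ for small~$s$ by $E(s, P(s)) = 1$ and $P(0) = \ln d$.
By compactness of~$\R/2\pi\Z$ there is~$\varepsilon > 0$ such that for all small~$s$ the function $-\partial_u \eta(s, \cdot, 0)$ extends meromorphically to $\Re u > \ln d - 2\varepsilon$.
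Its poles are the points of $P(s) + 2\pi i\Z$; they are simple and have residue~$1$.
The function $\sum_{n \ge 1} e^{n(P(s) - u)} = (e^{u - P(s)} - 1)^{-1}$ has the same principal parts.
Applying Cauchy's estimate to the difference on the line $\Re u = \ln d - \varepsilon$, we obtain
\begin{equation}\label{e:low}
W_n(s, 0) = e^{nP(s)} + O(d^n e^{-\varepsilon n}),
\end{equation}
uniformly for~$s$ in a complex neighborhood of~$0$.

\partn{Step 3}
Taking~$s = 0$ gives $\#\Per_n^* = d^n + O(d^n e^{-\varepsilon n})$.
The map~$f^n$ has at most~$d^n + 1$ fixed points, of which~$O(d^{n/2})$ have a smaller period.
So~$\Per_n$ and~$\Per_n^*$ differ by $O(d^n e^{-\varepsilon n})$ points, and it is enough to prove the assertions for the numbers~$(f^n)'(p)$ with~$p \in \Per_n^*$.

Differentiating~\eqref{e:low}, we see that $d^{-n} \sum_{p \in \Per_n^*} \frac{1}{n} \ln|(f^n)'(p)|$ converges to~$-P'(0)$.
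The same expression with the sum taken over all repelling fixed points of~$f^n$ converges to~$\chi$ by~\cite{BDM08}.
Its summands are uniformly bounded, so $P'(0) = -\chi$.
Differentiating once more,
$$ d^{-n} \sum_{p \in \Per_n^*} \left( \ln|(f^n)'(p)| - n\chi \right)^2 = n P''(0) + O(n^2 e^{-\varepsilon n}). $$
Thus $P''(0) \ge 0$.
If~$P''(0) = 0$, this formula would give $d^{-n} |W_n(i, 0)| \to 1$, contradicting~\eqref{e:high}.
So $P''(0) = \sigma^2$ for some~$\sigma > 0$.

\partn{Step 4}
Fix $\tau_0 \in (0, 1)$ so small that for $|b| \le \tau_0$ the estimate~\eqref{e:low} holds at~$s = ib$, and
$$ \left| d^{-n} e^{nP(ib)} - e^{-in\chi b - n\sigma^2 b^2/2} \right| \le C n |b|^3 e^{-n\sigma^2 b^2/4}. $$
Integrating, we find that uniformly in~$x \in \R$,
$$ \gamma_n(x) := \frac{1}{2\pi} \int_{-\tau_0}^{\tau_0} d^{-n} e^{nP(ib) + ibx} \, db
= \frac{e^{-(x - n\chi)^2/(2\sigma^2 n)}}{\sigma\sqrt{2\pi n}} + O(1/n). $$
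Let~$G$ be an $h$-smoothing of~$I \times A$.
Since $|I| \le 1$, we have $\hG(ib, \ell) = O(h^{-N} (1 + |\xi|)^{-N})$ for each~$N$.
For a fixed large~$N$, formulas~\eqref{e:inversion}, \eqref{e:high} and~\eqref{e:low} give
\begin{multline*}
d^{-n} \sum_{p \in \Per_n^*} G\left( \ln|(f^n)'(p)|, \arg (f^n)'(p) \right)
\\ = \frac{1}{2\pi} \iint G(x, \vartheta) \gamma_n(x) \, dx \, d\vartheta + O(h^{-N} e^{-\varepsilon n})
\\ = |A| \int_I \gamma_n(x) \, dx + O(h + h^{-N} e^{-\varepsilon n}).
\end{multline*}
Taking $h = e^{-\varepsilon n/(N + 1)}$ proves the first assertion.
The second follows in the same way by smoothing~$A$ alone and using~\eqref{e:high} with~$b = 0$.
\end{proof}

\begin{proof}[Proof of part~2 of the Main Theorem and of Corollary~\ref{c:zeta}]
A TCE map has no parabolic cycles.
So if it has no critical point in~$J(f)$, it is uniformly hyperbolic, and then both results are those of~\cite{OW17}.
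Otherwise, take the IFS given by Proposition~\ref{p:TCE}.
The cycles that are not captured contribute~$O(T^t)$ to the count.
They contribute to~$\zeta$ a factor that is holomorphic and has no zeros on~$\Re s > t$.
So we consider only captured cycles.

By parts~1 and~2 of the Key Lemma there is $\varepsilon \in (0, \delta/2)$ such that, for admissible frequencies,
$$ D_\ell(s) := -\partial_s \eta(s, 0, \ell)
= \sum_{\cO} \sum_{j \ge 1} \ln|\lambda(\cO)| \, |\lambda(\cO)|^{-js} e^{-ij\ell \arg\lambda(\cO)} $$
extends holomorphically to $\Re s > \delta - 2\varepsilon$, except that~$D_0$ has a simple pole of residue~$1$ at~$s = \delta$.
Away from this pole, $D_\ell(s) = O((1 + |\xi|)^C)$.
The Euler product over the captured cycles is $\exp \eta(s, 0, 0)$, so Corollary~\ref{c:zeta} follows.

Let~$G$ be an $h$-smoothing of $[0, \ln T] \times A$.
Apply~\eqref{e:inversion} with $c = \delta + 1$ and move the line of integration to $\Re s = \delta - \varepsilon$, where $\hG(s, \ell) = O(T^{\delta - \varepsilon} h^{-N} (1 + |\xi|)^{-N})$.
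For a fixed large~$N$ we obtain
$$ \sum_{\cO} \sum_{j \ge 1} \ln|\lambda(\cO)| \, G\left( j\ln|\lambda(\cO)|, j\arg\lambda(\cO) \right)
= \hG(\delta, 0) + O(T^{\delta - \varepsilon} h^{-N}). $$
Here $\hG(\delta, 0) = |A| T^\delta/\delta + O(1 + h T^\delta)$.
Take $h = T^{-\varepsilon/(N + 1)}$.
Since $|\lambda(\cO)| \ge \rho^{-1}$, the case of the whole circle shows that~$O(T^\delta)$ cycles satisfy $|\lambda(\cO)| \le T$.
Hence the terms with~$j \ge 2$ contribute $O(T^{\delta/2} \ln T)$, and after reducing~$\varepsilon$,
$$ \sum_{|\lambda(\cO)| \le T, \ \arg\lambda(\cO) \in A} \ln|\lambda(\cO)| = |A| T^\delta/\delta + O(T^{\delta - \varepsilon}). $$
Summation by parts completes the proof.
\end{proof}

\section{Non-linearity}\label{s:nonlinearity}
In this section and the next we fix an IFS as in the Key Lemma.
Choose a letter~$o$, put $\mu = \phi_o'(x_o)$, and let $\Psi = \lim_k \mu^{-k} (\phi_o^k - x_o)$ be the linearizing coordinate of~$\phi_o$.
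It is univalent on~$\D$ and satisfies $\Psi \circ \phi_o = \mu\Psi$.
For each word~$w$, choose a holomorphic logarithm~$H_w$ of $(\Psi \circ \phi_w)'/\Psi'$ on~$\D$.
By the chain rule and the definition of~$\Psi$,
\begin{gather}
H_{vw}' = (H_v \circ \phi_w)' + H_w', \label{e:cocycle}
\\
\left( \ln \phi_{o^{N - |w|} w}' - \ln \phi_{o^N}' \right)' \to H_w'
\quad \text{uniformly on~$X$, as } N \to +\infty. \label{e:limit}
\end{gather}
The use of Ritt's Theorem in the following lemma is borrowed from~\cite{EvS11}.

\begin{lem}\label{l:nonlinear}
There is a finite set of words~$\cW$ such that the functions~$H_w'$, with~$w \in \cW$, have no common zero in~$X$.
\end{lem}
\begin{proof}
By compactness it is enough to show that the set of common zeros of all the functions~$H_w'$ is empty.
This set is closed in~$\D$, and by~\eqref{e:cocycle} each~$\phi_w$ maps it into itself.
So if it is not empty, it contains the infinite compact set~$\Lambda$, and every~$H_w$ is constant.
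In other words, every~$\phi_w$ is affine in the coordinate~$\Psi$.

The germ $\Phi = \iota \circ \Psi^{-1}$ satisfies $f^{m_o}(\Phi(z)) = \Phi(z/\mu)$, so it extends to a meromorphic function on~$\C$.
Since $\Lambda \neq \{ x_o \}$, there is a letter~$a$ with $x_a \neq x_o$.
Put $m = m_a m_o$ and $\nu = \mu^{-m_a}$.
In the coordinate~$\Psi$, the inverse of~$\phi_a^{m_o}$ has the form $z \mapsto \alpha z + \beta$ with~$\beta \neq 0$, and
$$ \Phi(\nu z) = f^m(\Phi(z)) = \Phi(\alpha z + \beta). $$
So~$\Phi$ is invariant by $z \mapsto (\alpha/\nu) z + \beta$.
Applying~$f^m$ to this identity shows that~$\Phi$ is also invariant by $z \mapsto (\alpha/\nu) z + \nu\beta$.
Thus~$\Phi$ has the period $(\nu - 1)\beta \neq 0$.
By Ritt's Theorem~$f$ is integrable, contrary to our hypothesis.
\end{proof}

\begin{lem}\label{l:oscillation}
There are $c, r_* > 0$ and a finite set $Y \subset \Lambda$ with the following property.
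For every word~$v$ with $r_v \le r_*$ and every admissible~$\xi \neq 0$, there are $w \in \cW$ and $y, y' \in Y$ such that
$$ \left| \Re \left( \overline{\xi} \left( H_w(\phi_v(y)) - H_w(\phi_v(y')) \right) \right) \right| \ge c |\xi| r_v. $$
\end{lem}
\begin{proof}
Let~$(Y_n)$ be an increasing sequence of finite subsets of~$\Lambda$ with dense union.
Suppose that for each~$n$ the assertion with $Y = Y_n$ and $c = r_* = 1/n$ fails for some~$v_n$ and~$\xi_n$.
By Lemma~\ref{l:nonlinear}, after passing to a subsequence there is $w \in \cW$ such that $H_w'(\phi_{v_n}(0))$ converges to a non-zero number.
The univalent functions $(\phi_{v_n} - \phi_{v_n}(0))/r_{v_n}$ lie in a compact family of univalent functions, and $r_{v_n} \to 0$.
So along a further subsequence
$$ \Gamma_n = \frac{\overline{\xi_n}}{|\xi_n| r_{v_n}} \left( H_w \circ \phi_{v_n} - H_w(\phi_{v_n}(0)) \right) $$
converges locally uniformly to a univalent function~$\Gamma$ on~$\D$.
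By assumption, $\Re\Gamma$ is constant on~$\Lambda$.
So~$\Lambda$ is contained in a one-dimensional real analytic submanifold of~$\D$.
Since the IFS is thick, the Circle Theorem shows that~$J(f)$ is contained in a circle.
In particular, each~$\xi_n$ is real.

Choose a coordinate on~$\CC$ in which this circle is $\R \cup \{ \infty \}$ and $\iota(x_o) = 0$.
Then~$f$ and~$\mu$ are real, and $\iota'(x_o) \Psi = \lim_k \mu^{-k} \iota \circ \phi_o^k$ is real on~$\Lambda$.
As~$\Lambda$ has no isolated points and $\phi_w(\Lambda) \subset \Lambda$, the function $e^{H_w} = (\Psi \circ \phi_w)'/\Psi'$ is real on~$\Lambda$.
So $\Im H_w$ is constant on~$\phi_{v_n}(\Lambda)$ for large~$n$, and therefore $\Im\Gamma$ is constant on~$\Lambda$.
Thus~$\Gamma$ is constant on~$\Lambda$, contradicting its injectivity.
\end{proof}

\section{Transfer operators}\label{s:operators}
In this section we prove the Key Lemma.
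We endow the space of Lipschitz functions $\psi : X \to \C$ with the norm $\| \psi \| = \sup|\psi| + \Lip(\psi)$.
We denote by~$|\nabla\psi|$ the pointwise Lipschitz constant; since~$X$ is convex, $\Lip(\psi) = \sup|\nabla\psi|$.
Consider the operator
$$ L\psi = L_{s, u, \ell} \psi = \sum_{a \in \cA} g_a \cdot \psi \circ \phi_a,
\quad \text{so that} \quad
L^k \psi = \sum_{|w| = k} g_w \cdot \psi \circ \phi_w. $$
By~\eqref{e:Koebe} and~\eqref{e:sums}, when $(\Re s, \Re u)$ is close to~$(s_0, u_0)$ the operator~$L$ is bounded, it depends holomorphically on~$(s, u)$, and
\begin{equation}\label{e:trivial}
\| L^k \| \le C \sum_{|w| = k} \| g_w \| \le C (1 + |\xi|) e^{k \cP(\Re s, \Re u)}.
\end{equation}

\subsection{The leading eigenvalue}
The following lemma is standard.

\begin{lem}\label{l:RPF}
The number~$1$ is a simple eigenvalue of $L_0 = L_{s_0, u_0, 0}$, with a strictly positive eigenfunction~$h_*$.
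The rest of the spectrum lies in a disk of radius less than~$1$ centered at~$0$.
\end{lem}
\begin{proof}
By~\eqref{e:Koebe} and~\eqref{e:sums}, the functions~$L_0^k 1$ are uniformly Lipschitz and lie between two positive constants.
Let~$h_*$ be a uniform limit of a subsequence of their Ces{\`a}ro averages, so $L_0 h_* = h_*$.
Put
\begin{equation}\label{e:probabilities}
p_w = e^{-u_0 m_w} |\phi_w'|^{s_0} \frac{h_* \circ \phi_w}{h_*}
\quad \text{and} \quad
\cL\psi = \sum_{a} p_a \cdot \psi \circ \phi_a.
\end{equation}
Then~$\cL$ is conjugate to~$L_0$, we have $\sum_{|w| = k} p_w = 1$, and the functions~$\ln p_w$ are uniformly Lipschitz.
Hence $\Lip(\cL^k \psi) \le K\rho^k \Lip(\psi) + C \sup|\psi|$.
By the theorem of Ionescu-Tulcea and Marinescu, it remains to show that if $\cL\psi = \omega\psi$ with $|\omega| = 1$ and $\psi \neq 0$, then~$\omega = 1$ and~$\psi$ is constant.
At a point~$x$ where~$|\psi|$ is maximal, $\psi(\phi_w(x)) = \omega^{|w|} \psi(x)$ for every word~$w$.
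Taking powers of a letter gives~$\omega = 1$, and taking powers of arbitrary words shows that~$\psi$ is constant on~$\Lambda$.
Every point of~$\phi_w(X)$ is within~$2K\rho^{|w|}$ of~$\Lambda$, so $\psi = \lim_k \cL^k \psi$ is constant.
\end{proof}

\subsection{Cancellation}
\begin{prop}\label{p:cancellation}
For every~$\tau_0 > 0$ there are $C, \varepsilon > 0$ such that
$\| L^k \| \le C (1 + |\xi|)^C e^{-\varepsilon k}$
for all~$k \ge 0$, whenever $\Re s = s_0$, $\Re u = u_0$, and~$\xi$ is admissible with $|\xi| \ge \tau_0$.
\end{prop}
\begin{proof}
Put $\tau = |\xi|$ and $\Theta_w = \Re(\overline{\xi} \ln\phi_w') - m_w \Im u$.
After conjugating by~$h_*$, the operator~$L^k$ becomes
$\psi \mapsto \sum_{|w| = k} p_w e^{i\Theta_w} \psi \circ \phi_w$.
Increase the constant~$K$ in~\eqref{e:Koebe}, depending on~$\tau_0$, so that for every word~$w$,
$$ |\nabla \ln p_w| \le K\tau \quad \text{and} \quad |\nabla\Theta_w| \le K\tau. $$
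Let $\cW$, $Y$, $c$ and~$r_*$ be as in~\S\ref{s:nonlinearity}.
Fix~$N$ larger than the lengths of the words in~$\cW$, such that for each $w \in \cW$ the two sides of~\eqref{e:limit} differ by at most~$c/(4K)$ on~$X$, and such that
$$ \kappa := K\rho^N \le \min \{ 1/4, \ c/(1024 K^2) \}. $$
By~\eqref{e:trivial} it is enough to estimate the powers of~$L^N$.
So, for the rest of this proof, a \emph{letter} is an element of~$\cA^N$; words, their lengths, and~$\cL$ refer to this new alphabet.
Adding a letter at either end of a word~$v$ multiplies~$r_v$ by at most~$\kappa$.
Let~$\cA_0$ be the finite set formed by the letters~$o^N$ and $o^{N - |w|} w$, for~$w$ in~$\cW$.
None of the constants below depends on~$\xi$ or on~$\Im u$.

\partn{Step 1: Majorants}
We say that a strictly positive function~$h$ \emph{dominates}~$\psi$ if
$$ |\psi| \le h, \qquad |\nabla\psi| \le 8K\tau h, \qquad |\nabla h| \le 8K\tau h. $$
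For such a pair and each letter~$a$, put
$$ P_a = p_a \cdot h \circ \phi_a, \qquad V_a = (\psi/h) \circ \phi_a, \qquad U_a = e^{i\Theta_a} V_a. $$
The image of~$\psi$ by our operator is $\widetilde{\psi} = \sum_a P_a U_a$.
We have $|U_a| \le 1$ and
$$ |\nabla V_a| \le 16K\kappa\tau, \qquad |\nabla U_a| \le 5K\tau, \qquad |\nabla \ln P_a| \le 3K\tau. $$
Put $\gamma_a = 1$ for $a \notin \cA_0$, and for $a \in \cA_0$ put
$$ \gamma_a = 1 - \eta_0 \left( 1 - |U_a| + \sum_{a' \in \cA_0} \frac{P_{a'}}{P_a + P_{a'}} |U_a - U_{a'}|^2 \right). $$
Here $\eta_0 > 0$ depends only on~$K$ and~$\#\cA_0$.
We take it so small that $\eta_0 \le 1/(3(\#\cA_0)^2)$, $\gamma_a \ge 1/2$ and $|\nabla\gamma_a| \le \tau$.
We claim that $\widetilde{h} = \sum_a \gamma_a P_a$ dominates~$\widetilde{\psi}$.

For $P, P' > 0$ and $|U|, |U'| \le 1$, the identity
$$ |PU + P'U'|^2 = (P + P')(P|U|^2 + P'|U'|^2) - PP'|U - U'|^2 $$
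gives $|PU + P'U'| \le P + P' - \frac{PP'}{2(P + P')} |U - U'|^2$.
So the quantity $\sum_a P_a - |\widetilde{\psi}|$ is at least as large as each of the numbers
$$ P_a (1 - |U_a|) \quad \text{and} \quad \frac{P_a P_{a'}}{2(P_a + P_{a'})} |U_a - U_{a'}|^2. $$
By the choice of~$\eta_0$ it is at least $\sum_a (1 - \gamma_a) P_a$, and thus $|\widetilde{\psi}| \le \widetilde{h}$.
Differentiating term by term, both $|\nabla\widetilde{\psi}|$ and $|\nabla\widetilde{h}|$ are at most
$(2K + 8K\kappa)\tau \sum_a P_a \le 8K\tau\widetilde{h}$.
This proves the claim.
Finally, by the Cauchy-Schwarz inequality,
\begin{equation}\label{e:CS}
\widetilde{h}^2 \le Q \cdot \cL(h^2), \quad \text{where} \quad Q = \sum_a p_a \gamma_a^2 \le 1.
\end{equation}

\partn{Step 2: A gain at scale~$1/\tau$}
Put $\Delta_1 = \min \{ 1/(2K^2), \ \tau_0 r_*, \ \tau_0/2 \}$.
We prove that for each $\Delta_0 \in (0, \Delta_1)$ there are $\eta_1 \in (0, 1)$, an integer~$q \ge 1$ and a finite set~$\Omega$ of words of length~$q$, all independent of~$(\psi, h)$, such that:
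\begin{quote}
$(*)$ \ For every word~$v$ with $\Delta_0 \le \tau r_v \le \Delta_1$ there is $v' \in \Omega$ such that $Q \le 1 - \eta_1$ on~$\phi_{vv'}(X)$.
\end{quote}

Put $\Delta = \tau r_v$.
Since $r_v \le r_*$, Lemma~\ref{l:oscillation} provides~$w$, $y$ and~$y'$.
Put $x = \phi_v(y)$ and $x' = \phi_v(y')$, so that $\tau|x - x'| \le 2K\Delta$.
Let $a = o^N$, let $a' \in \cA_0$ be the letter associated with~$w$, and put $\Theta = \Theta_a - \Theta_{a'}$.
By the choices of~$N$ and~$\Delta_1$,
$$ c\Delta/2 \le |\Theta(x) - \Theta(x')| \le 4K^2\Delta \le \pi, $$
so $|e^{i\Theta(x)} - e^{i\Theta(x')}| \ge c\Delta/4$.
If $|U_a(x)| \le 1/2$, then $\gamma_a(x) \le 1 - \eta_0/2$.
Otherwise consider $B = e^{i\Theta} V_a - V_{a'}$, whose modulus is $|U_a - U_{a'}|$.
It satisfies
$$ |B(x) - B(x')| \ge c\Delta/8 - 32K\kappa\tau|x - x'| \ge c\Delta/16. $$
So $|U_a - U_{a'}| \ge c\Delta_0/32$ at~$x$ or at~$x'$.
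At that point, one of the numbers~$\gamma_a$ and~$\gamma_{a'}$ is at most $1 - \eta_0 (c\Delta_0/32)^2/2$.

In all cases there are $a'' \in \cA_0$ and $y'' \in Y$ with $\gamma_{a''}(\phi_v(y'')) \le 1 - 2\eta_2$, where $\eta_2 > 0$ is a constant determined by~$\eta_0$, $c$ and~$\Delta_0$.
The Lipschitz constant of $\gamma_{a''} \circ \phi_v$ is at most $K\Delta \le 1$.
Choose~$q$ and~$\Omega$ so that the $\eta_2$-neighborhood of each point of~$Y$ contains~$\phi_{v'}(X)$ for some $v' \in \Omega$.
Then~$(*)$ holds with $\eta_1 = \eta_2 \min_{a \in \cA_0} \min_X p_a$.

\partn{Step 3: Random words}
Let $\| \psi_0 \| \le \min \{ 1, \tau_0 \}$, so that $h_0 = 1$ dominates~$\psi_0$.
Iterating Step~1 we obtain pairs~$(\psi_k, h_k)$, and functions~$Q_k$ satisfying~$(*)$ and $h_k^2 \le Q_k \cdot \cL(h_{k - 1}^2)$.
Fix~$n$ and $x \in X$, and choose a word $a_1 \cdots a_n$ at random with probability $p_{a_1 \cdots a_n}(x)$.
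Then
\begin{equation}\label{e:expectation}
h_n(x)^2 \le \mathbb{E} \prod_{k = 1}^n Q_k \left( \phi_{a_{k + 1} \cdots a_n}(x) \right).
\end{equation}
We have $p_{vw} = (p_v \circ \phi_w) \, p_w$, and the functions~$\ln p_w$ are uniformly Lipschitz.
So, for every word~$v'$ with $j + |v'| \le n$, the conditional probability given $a_1, \ldots, a_j$ that the next letters spell~$v'$ lies between $C^{-1} p_{v'}(0)$ and $C p_{v'}(0)$.

Put $R_j = -\ln r_{a_j}$.
Since~$\cP$ is finite near~$(s_0, u_0)$, there is $\varepsilon_0 > 0$ with $\sum_a p_a(0) r_a^{-\varepsilon_0} < +\infty$.
We can therefore fix~$M$ so large that the conditional expectation of $\exp(\varepsilon_0 R_j \mathbf{1}_{R_j > M})$ given $a_1, \ldots, a_{j - 1}$ is always at most~$e^{\varepsilon_0/24}$.
By Markov's inequality, outside an event of probability at most~$e^{-\varepsilon_0 n/24}$ we have
\begin{equation}\label{e:large letters}
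\sum_{j = 1}^n R_j \mathbf{1}_{R_j > M} \le n/12.
\end{equation}
We use Step~2 with $\Delta_0 = \Delta_1 e^{-M}/K$, and assume for now that
\begin{equation}\label{e:long}
n \ge 4 \left( \log_2(\tau/\Delta_1) + q + 1 \right).
\end{equation}

For $1 \le k \le n/2$, let~$j(k)$ be the least~$j > k$ such that $\tau r_{a_{k + 1} \cdots a_j} \le \Delta_1$.
By~\eqref{e:long} it exists and $j(k) \le n - q$.
If $j(k) = j$, then
$$ \Delta_1 < \tau r_{a_{k + 1} \cdots a_{j - 1}} \le K e^{R_j} \Delta_1. $$
The middle term is at least doubled when~$k$ increases by~$1$, and $e^{R_j} \ge 2K$.
So there are at most~$3R_j$ values of~$k$ with $j(k) = j$.
Call~$j$ \emph{favorable} if $R_j \le M$ and $j = j(k)$ for some~$k$.
This depends only on $a_1, \ldots, a_j$, and it implies that $\Delta_0 \le \tau r_{a_{k + 1} \cdots a_j} \le \Delta_1$.
When~\eqref{e:large letters} holds, the number of favorable indices is at least $(n/4 - 1)/(3M) \ge n/(24M)$.

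Let~$j_1$ be the first favorable index, and let~$j_{i + 1}$ be the first one that is at least $j_i + q$.
These are stopping times, and when~\eqref{e:large letters} holds the first $n' = \lceil n/(24Mq) \rceil$ of them are defined.
Let~$k_i$ be the least integer with $j(k_i) = j_i$; the integers~$k_i$ are distinct.
Apply~$(*)$ to~$Q_{k_i}$ and $v = a_{k_i + 1} \cdots a_{j_i}$.
Given $a_1, \ldots, a_{j_i}$, the next~$q$ letters spell the resulting word~$v'$ with probability at least $\pi_0 = C^{-1} \min_{v'' \in \Omega} p_{v''}(0)$.
When they do, the factor of index~$k_i$ in~\eqref{e:expectation} is at most $1 - \eta_1$.
Whether they do is known by time~$j_{i + 1}$.
Conditioning successively, we obtain
$$ h_n(x)^2 \le e^{-\varepsilon_0 n/24} + (1 - \pi_0 \eta_1)^{n'} \le 2 e^{-2\varepsilon n}. $$
If~\eqref{e:long} fails, then $h_n \le 1 \le C (1 + \tau)^C e^{-\varepsilon n}$.
Since $\| \psi_n \| \le (1 + 8K\tau) \sup h_n$, the proposition follows.
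\end{proof}

\subsection{Proof of the Key Lemma}
We pass from operators to periodic points by the telescoping argument of Ruelle~\cite{Rue90}, see also~\cite{PS98}.
For a word~$v$ put $y_v = \phi_v(0)$, and let~$v^-$ be~$v$ without its last letter.
Since $\sum_{|w| = i} g_{vw} = L^i g_v$, we have
\begin{multline}\label{e:Ruelle}
Z_k = L^k 1(0)
+ \sum_{j = 1}^k \sum_{|v| = j} \left( L^{k - j} g_v(y_v) - L^{k - j} g_v(y_{v^-}) \right)
\\ + \sum_{|w| = k} \left( g_w(x_w) - g_w(y_w) \right).
\end{multline}
Both $|y_v - y_{v^-}|$ and $|x_v - y_v|$ are $O(\rho^{|v|})$.
We restrict to parameters with $e^{\cP(\Re s, \Re u)} \le \rho^{-1/2}$.
Then by~\eqref{e:trivial},
\begin{equation}\label{e:Z bound}
|Z_k| \le C (1 + |\xi|) \sum_{j = 0}^k \rho^{j/2} \| L^{k - j} \|.
\end{equation}

\partn{Part 1}
By~\eqref{e:Z bound}, it is enough to extend Proposition~\ref{p:cancellation} to parameters $s = s_0 + s_1 + ib$ and $u = u_0 + u_1 + i\beta$, with $s_1, u_1 \in (-\varepsilon, \varepsilon)$ and~$\varepsilon$ small.
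The function
$$ z \mapsto \ln \left\| L^k_{s_0 + ib + 2z s_1, \ u_0 + i\beta + 2z u_1, \ \ell} \right\| $$
is subharmonic near the half disk $\{ |z| \le 1, \ \Re z \ge 0 \}$.
If $\varepsilon < \tau_0/4$, then Proposition~\ref{p:cancellation}, applied with~$\tau_0/2$, bounds it on the vertical diameter by $C \ln(2 + |\xi|) - \varepsilon_1 k$, with $\varepsilon_1 > 0$ independent of~$\varepsilon$.
On the rest of the boundary, \eqref{e:trivial} bounds it by $C \ln(2 + |\xi|) + \varepsilon_2 k$, where $\varepsilon_2 \to 0$ as $\varepsilon \to 0$.
Let $\varpi > 0$ be the harmonic measure of the diameter seen from $z = 1/2$.
The value of the function at this point is at most $C \ln(2 + |\xi|) - (\varpi\varepsilon_1 - \varepsilon_2) k$.
For small~$\varepsilon$ this is the desired estimate.

\partn{Part 2}
By Lemma~\ref{l:RPF} and analytic perturbation theory, for~$\ell = 0$ and~$(s, u)$ near~$(s_0, u_0)$ we have $L^k = E^k \Pi + O(e^{-\varepsilon k})$.
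The eigenvalue~$E$ and the rank one projection~$\Pi$ are holomorphic in~$(s, u)$.
For real parameters $E = e^{\cP}$, by~\eqref{e:sums}.
Since $r_w \le \rho^{|w|}$ and $m_w \ge |w|$, at~$(s_0, u_0)$ we have $\partial_s E \le \ln\rho$ and $\partial_u E \le -1$.
Shrink the neighborhood so that $|E| > \rho^{1/4}$.
Substituting in~\eqref{e:Ruelle} gives $Z_k = \alpha E^k + O(e^{-\varepsilon k})$, where
$$ \alpha = \Pi 1(0) + \sum_{j \ge 1} E^{-j} \sum_{|v| = j} \left( \Pi g_v(y_v) - \Pi g_v(y_{v^-}) \right). $$
It remains to show that $\alpha = 1$.
Write $\Pi\psi = \nu(\psi) h$, with~$\nu$ a bounded functional and $\nu(h) = 1$.
Since $\sum_a \Pi g_{va} = \Pi L g_v = E \, \Pi g_v$, the series telescopes, and
$$ \alpha = \lim_{j \to +\infty} E^{-j} \sum_{|v| = j} \nu(g_v) h(y_v). $$
On the other hand, $1 = E^{-j} \nu(L^j h) = E^{-j} \sum_{|v| = j} \nu(g_v \cdot h \circ \phi_v)$.
As $\| h \circ \phi_v - h(y_v) \| = O(\rho^{|v|})$, the two expressions differ by $O(|E|^{-j} \rho^{j/2})$.
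So $\alpha = 1$.

\partn{Part 3}
Since $s_0 = 0$, we have $\sum_a e^{-u_0 m_a} = 1$.
The operator $L = L_{0, u_0 + i\beta, 0}$ multiplies constant functions by a number of modulus less than~$1$, and it satisfies $\Lip(L^k \psi) \le K\rho^k \Lip(\psi)$.
So its spectral radius is less than~$1$.
Hence~$\| L^k \|$ is exponentially small, uniformly for nearby parameters, and we conclude by~\eqref{e:Z bound}.
\qed

\section{Constructing the IFS}\label{s:construction}
\subsection{Arbitrary rational maps}
In this subsection we prove Proposition~\ref{p:general}.
We combine the counting of inverse branches of~\cite{FLM83,Lyu83}, the shrinking neighborhoods of~\cite{Prz98}, and the construction of nice sets of~\cite{Riv07}.

Choose a coordinate in which~$\infty$ is a fixed point of~$f$, and~$0$ is a point of~$J(f)$ that is neither periodic nor in the forward orbit of a critical point.
In this subsection we use the Euclidean metric.
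For a small $r > 0$, to be fixed below, put $D(t) = \{ |z| < tr \}$ and $D_j = D(3 + 1/j)$ for~$j \ge 1$.
A \emph{branch of order~$n$} is a holomorphic map~$\phi$ on~$D(3)$ such that $f^n \circ \phi$ is the identity.
It is univalent and takes values in~$\C$.
Distinct branches of the same order have disjoint images, and the same holds for their extensions to a larger disk.
For $1 \le j \le n$ put $\phi^{(j)} = f^{n - j} \circ \phi$.
We say that a branch~$\phi$ of order~$n \ge 1$ is \emph{regular} if for each $j \in \{ 1, \ldots, n \}$:
\begin{enumerate}
\item[(R1)] $\phi^{(j)}$ extends holomorphically to~$D_j$;
\item[(R2)] if $\phi^{(j)}(D_{j + 1})$ meets~$D(4)$, then its diameter is at most~$r/2$.
\end{enumerate}
If~$\phi$ is regular, then so is each~$\phi^{(j)}$.
Let~$\psi$ be a regular branch, or the identity regarded as a branch of order~$0$.
We call~$\psi$ \emph{defective} if fewer than~$d$ regular branches~$\phi$ satisfy $f \circ \phi = \psi$.

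\begin{lem}\label{l:defective}
The number~$N_j$ of defective branches of order~$j - 1$ is at most~$C j^{20}$, with~$C$ independent of~$r$.
For each fixed~$j$ we have $N_j = 0$ when~$r$ is small.
\end{lem}
\begin{proof}
The sets~$\psi(D_j)$, with~$\psi$ as above of order~$j - 1$, are pairwise disjoint.
So at most~$2d - 2$ of them contain a critical value.
For each remaining~$\psi$ there are~$d$ branches~$\phi$, defined on~$D_j$, with $f \circ \phi = \psi$.
Suppose one of them is not regular.
Then $\diam\phi(D_{j + 1}) > r/2$, and there is $z \in D_{j + 1}$ with $\phi(z) \in D(4)$.
The radii of~$D_j$ and~$D_{j + 1}$ differ by at least~$r/(2j^2)$.
So by Koebe's theorems the distortion of~$\phi$ on~$D_{j + 1}$ is~$O(j^8)$, we have $|\phi'(z)| \ge C^{-1} j^{-8}$, and~$\phi(D_j)$ contains the disk of radius $C^{-1} j^{-10} r$ centered at~$\phi(z)$.
These disks are pairwise disjoint and contained in~$D(5)$, so there are~$O(j^{20})$ of them.

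For small~$r$ the disk~$D(4)$ contains no critical value of~$f^j$ and is disjoint from its first~$j$ images.
This gives the second assertion.
\end{proof}

Put $\epsilon_j = N_j d^{-(j - 1)}$, and fix~$r$ so small that
\begin{equation}\label{e:failure}
\sum_{j \ge 1} \epsilon_j d^{j/2} \le 1/4.
\end{equation}

\begin{lem}\label{l:nice}
There is an open set~$V$ with $D(1) \subset V \subset D(3/2)$, such that for every regular branch~$\phi$ the set~$\phi(D(2))$ is either contained in~$V$ or disjoint from it.
\end{lem}
\begin{proof}
Call~$\phi(D(2))$ a \emph{piece of order~$n$} when~$\phi$ is regular of order~$n$.
We claim that if a finite union~$U$ of pieces is connected and meets~$D(2)$, then $\diam U \le r/2$.
We argue by induction on the largest order.
Let~$\phi(D(2))$ be a piece of least order~$m$ in the union.
Then~$f^m(U)$ is connected, and it is the union of~$D(2)$ and of a possibly empty family of pieces to which the induction hypothesis applies.
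Each component of the union of this family meets~$D(2)$, so $f^m(U) \subset D(3)$.
Since~$\phi(D(3))$ is a component of~$f^{-m}(D(3))$, it contains~$U$.
So it meets~$D(2)$, and~(R2) proves the claim.

Let~$V$ be the union of~$D(1)$ and of those components of the union of all the pieces that meet~$D(1)$.
By the claim, $V \subset D(3/2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:general}]
Let~$\cM$ be the set of regular branches~$\phi$ with $\phi(D(2)) \subset V$.
By Lemma~\ref{l:nice}, a regular branch that maps some point of~$V$ into~$V$ belongs to~$\cM$.

\partn{Step 1: The IFS}
Let $\phi, \psi \in \cM$, and let~$m$ be the order of~$\psi$.
By~(R2) we have $\psi(D_{m + 1}) \subset D(2)$.
Now $(\phi \circ \psi)^{(j)}$ is equal to~$\psi^{(j)}$ for $j \le m$, and to $\phi^{(j - m)} \circ \psi$ for $j > m$.
It follows that $\phi \circ \psi$ is regular, so~$\cM$ is a semigroup.
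It is generated by the family $(\phi_a)_{a \in \cA}$ of its elements that are not compositions of two elements of~$\cM$.
Let~$m_a$ be the order of~$\phi_a$.
We identify~$D(2)$ with~$\D$ by $\iota(x) = 2rx$, and obtain an IFS with $\rho = 3/4$.

The sets~$\phi_a(V)$ are pairwise disjoint.
Indeed, suppose that~$\phi_a(V)$ meets~$\phi_{a'}(V)$, with $a \neq a'$.
Then the orders differ, say $m_a < m_{a'}$.
The regular branch $\psi = f^{m_a} \circ \phi_{a'}$ maps a point of~$V$ into~$V$, so $\psi \in \cM$.
Then $\phi_{a'} = \phi_a \circ \psi$, a contradiction.
In particular, distinct words define distinct elements of~$\cM$.

\partn{Step 2: Faithfulness}
Let~$\cO$ be a captured cycle, and let $S \subset V$ be the set of its points of the form~$x_w$.
Suppose that $p, p' \in S$ and $f^j(p') = p$, with~$j \ge 1$.
If $\phi \in \cM$ fixes~$p$ and has order at least~$j$, then~$\phi^{(j)}$ maps~$p$ to~$p'$, so it belongs to~$\cM$.
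It is the only branch of order~$j$ mapping~$p$ to~$p'$.
Consequently, it factors in~$\cM$ at each $i \in \{ 1, \ldots, j - 1 \}$ for which $f^i(p') \in S$.
Conversely, suppose that $\phi^{(j)} = \psi_1 \circ \psi_2$ with $\psi_1, \psi_2 \in \cM$, and let $\psi_3 \in \cM$ map~$p'$ to~$p$.
Then the point~$\psi_2(p)$ of~$\cO$ is fixed by $\psi_2 \circ \psi_3 \circ \psi_1$, so it is in~$S$.
Thus the word of an element of~$\cM$ fixing a point of~$S$ is obtained by going around~$\cO$ a whole number of times and cutting at each visit to~$S$.
So the IFS is faithful.

\partn{Step 3: Exponential tails}
Consider the random backward orbit $z_0 = 0, z_1, z_2, \ldots$, in which~$z_{i + 1}$ is chosen uniformly among the~$d$ preimages of~$z_i$, counted with multiplicity.
When $z_i \in V$, we say that \emph{the trial at time~$i$ fails with length~$j$} if~$j \ge 1$ is the least integer such that no regular branch of order~$j$ maps~$z_i$ to~$z_{i + j}$.
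In that case $z_{i + j - 1} = \psi(z_i)$ for a defective~$\psi$ of order~$j - 1$.
So, given $z_0, \ldots, z_i$, this has probability at most~$\epsilon_j$.

Choose~$k \ge 1$ with $f^k(V \cap J(f)) = J(f)$.
From any point of~$J(f)$, the orbit is in~$V$ after~$k$ steps with probability at least~$d^{-k}$.
So there is $\varepsilon \in (0, \frac{1}{2}\ln d)$ such that, from any point of~$J(f)$, the time~$W \ge 1$ until the next visit to~$V$ satisfies $\mathbb{E} \, e^{\varepsilon W} \le 2$.

Wait for the first visit to~$V$ at a positive time and start a trial.
If it fails, wait for the first visit to~$V$ after the failure, start a new trial, and so on.
By~\eqref{e:failure}, almost surely one of these trials never fails.
By the strong Markov property, its starting time~$i_* \ge 1$ satisfies
$$ \mathbb{E} \, e^{\varepsilon i_*} \le \sum_{l \ge 0} 2^{l + 1} 4^{-l} = 4. $$
If $m_a = n$ and $z_n = \phi_a(0)$, then $i_* \ge n$.
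For otherwise~$\phi_a$ would be the composition of $\phi_a^{(i_*)} \in \cM$ and of the regular branch of order~$n - i_*$ mapping~$z_{i_*}$ to~$z_n$, which is also in~$\cM$.
The events $z_n = \phi_a(0)$ with $m_a = n$ are pairwise disjoint, and each has probability~$d^{-n}$.
Therefore
\begin{equation}\label{e:tails}
\# \{ a \in \cA : m_a = n \} \le 4 d^n e^{-\varepsilon n}.
\end{equation}

\partn{Step 4: Normalization and thickness}
Let $U \subset V$ be an open set meeting~$J(f)$, and choose~$k \ge 1$ with $f^k(U \cap J(f)) = J(f)$.
Consider the event that $z_n \in U$ and that the trial at time~$0$ has not failed by time~$n$.
Conditioning on $z_0, \ldots, z_{n - k}$, its probability is at least $\frac{3}{4} d^{-k} - \sum_{j > n - k} \epsilon_j$.
So for all large~$n$,
\begin{equation}\label{e:many}
\# \{ w : m_w = n, \ \phi_w(0) \in U \} \ge d^{n - k}/2.
\end{equation}
In particular, $\gcd \{ m_a \} = 1$.
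Put $\Phi(z) = \sum_a z^{m_a}$, so that $\sum_w z^{m_w} = \Phi(z) + \Phi(z)^2 + \cdots$.
There are at most~$d^n$ branches of order~$n$, so this series converges for $0 < z < 1/d$.
By~\eqref{e:many} it diverges at $z = 1/d$.
Hence $\Phi(1/d) = 1$, that is, $\cP(0, \ln d) = 0$.
Since~$r_a^{-1}$ is comparable to the multiplier of~$f^{m_a}$ at~$x_a$, we have $|\ln r_a| \le C m_a$.
By~\eqref{e:tails}, $\cP$ is then finite near $(0, \ln d)$.

Finally, the sets~$\phi_w(V)$ with~$w$ of a given length are pairwise disjoint, and each contains a disk of radius comparable to~$r_w$.
As $r_w \le \rho^{|w|}$, we have $r_w \to 0$ along every sequence of distinct words.
So~\eqref{e:many} implies that~$\Lambda$ meets~$\overline{U}$.
Thus~$\Lambda$ contains $J(f) \cap V$, and the IFS is thick.
\end{proof}

\subsection{Topological Collet-Eckmann maps}
Let~$f$ be a TCE map such that the set~$\mathcal{C}$ of its critical points in~$J(f)$ is not empty.
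We recall the induced map of~\cite{PR07}.
A \emph{nice set} is a union $V = \bigcup_{c \in \mathcal{C}} V^c$ of pairwise disjoint simply connected open neighborhoods of the points of~$\mathcal{C}$, such that $f^n(\partial V) \cap V = \emptyset$ for all~$n \ge 1$.
Two nice sets form a \emph{nice couple}~$(\hV, V)$ if $\overline{V} \subset \hV$ and $f^n(\partial V) \cap \hV = \emptyset$ for all~$n \ge 1$.
A \emph{pull-back} of~$\hV$ is a component of~$f^{-n}(\hV)$, with~$n \ge 1$.
By definition, a pull-back of~$\hV$ that meets~$V$ is contained in~$V$.

An integer~$m \ge 1$ is a \emph{good time} for $z \in V$ if $f^m(z) \in V$ and~$f^m$ is univalent on the component of~$f^{-m}(\hV)$ containing~$z$.
The \emph{canonical induced map} is $F(z) = f^{m(z)}(z)$, where~$m(z)$ is the least good time of~$z$.
It maps each component of its domain conformally onto some~$V^c$, and the inverse extends to a univalent map from~$\hV^c$ into~$V$.
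Let~$J(F)$ be the set on which all the iterates of~$F$ are defined.

\begin{generic}[Theorem (Przytycki and Rivera-Letelier)]
There are nice couples, with~$\hV$ contained in an arbitrarily small neighborhood of~$\mathcal{C}$, for which:
\begin{enumerate}
\item[(a)] $F$ is topologically mixing on~$J(F)$;
\item[(b)] $\HD((J(f) \cap V) \setminus J(F)) < \delta$;
\item[(c)] $\sum_W (\diam W)^\alpha < +\infty$ for some $\alpha \in (0, \delta)$, where~$W$ runs over the components of the domain of~$F$;
\item[(d)] $F$ has a conformal probability measure of exponent~$\delta$ carried by~$J(F)$.
\end{enumerate}
\end{generic}
This is the Key Lemma of~\cite{PR07}, together with the constructions of nice couples and of the conformal measure in that paper; see also~\cite{PR11}.\footnote{To simplify their exposition, these authors assume that no point of~$\mathcal{C}$ is mapped to another one, and indicate how to treat the general case. The arguments below allow such relations.}

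Let us sort the cycles of~$f$.
For a cycle $\cO \subset J(f)$, let~$S(\cO)$ be the set of those $p \in \cO \cap V$ such that the component of~$\hV$ containing~$p$ can be pulled back univalently along~$\cO$ any number of times.
Every periodic point of~$F$ in~$\cO$ belongs to~$S(\cO)$.
For $p \in S(\cO)$, an integer~$m \ge 1$ is a good time if and only if $f^m(p) \in S(\cO)$.
Indeed, if~$m$ is a good time, the corresponding pull-back contains~$p$, so it lies in~$V$ and can be pulled back further; the converse is clear.
Thus, if~$S(\cO)$ is not empty, it is the only cycle of~$F$ in~$\cO$, and its return times add up to~$\#\cO$.
We call~$\cO$ \emph{bad} if it meets~$V$ and~$S(\cO)$ is empty.
The next lemma is a version for cycles of the count of bad pull-backs in~\cite{PR07}.

\begin{lem}\label{l:bad}
Let $\gamma > 0$.
If~$\hV$ is small enough, then the number of bad cycles of period~$n$ is~$O(e^{\gamma n})$.
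\end{lem}
\begin{proof}
Let~$N$ be a large integer.
Take~$\hV$ so small that it is disjoint from the forward orbits of the critical points in the Fatou set, and that for $c \in \mathcal{C}$ and $1 \le m < N$ we have $f^m(c) \in \hV$ only if $f^m(c) \in \mathcal{C}$.

Write a bad cycle of period~$n$ as $(p_j)_{j \in \Z}$, with $f(p_j) = p_{j + 1}$.
For~$j$ with $p_j \in V$, let $j^* < j$ be the largest integer such that the pull-back of~$\hV$ from~$p_j$ to~$p_{j^*}$ contains a critical point.
This critical point is in~$\mathcal{C}$, so the pull-back is contained in~$V$ and $p_{j^*} \in V$.
If $j^* < i < j$ and $p_i \in V$, then the pull-back from~$p_j$ to~$p_i$ is contained in~$V$, and hence $i^* \ge j^*$.
Choose~$j_0$ maximizing the $n$-periodic function $j - j^*$.
By what we just showed, $j_0 - n$ lies in no open interval~$(j^*, j)$.
So the sequence defined by $j_i = j_{i - 1}^*$ satisfies $j_l = j_0 - n$ for some~$l \ge 1$.

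Put $n_i = j_{i - 1} - j_i$, and define $c_i \in \mathcal{C}$ by $p_{j_i} \in V^{c_i}$, so that $c_l = c_0$.
The component~$Y_i$ of~$f^{-n_i}(\hV)$ containing~$p_{j_i}$ also contains~$c_i$, so it is determined by~$(c_i, n_i)$.
It is contained in~$V^{c_i}$, and $f^{n_i} : Y_i \to \hV^{c_{i - 1}}$ is proper of degree at most~$d$.
The composition of these~$l$ maps is a proper map of degree at most~$d^l$, from a relatively compact open subset of~$\hV^{c_0}$ onto~$\hV^{c_0}$.
By the argument principle it has at most~$d^l$ fixed points, and~$p_{j_0}$ is one of them.

If $n_i < N$, then $f^{n_i}(c_i) = c_{i - 1}$.
As no point of~$\mathcal{C}$ is periodic, this cannot happen for all~$i$, nor for~$2d - 2$ cyclically consecutive values of~$i$.
Hence $l \le 2dn/N$, and the number of bad cycles of period~$n$ is at most
$\sum_{l \le 2dn/N} \binom{n}{l} (2d^2)^l$.
For large~$N$ this is~$O(e^{\gamma n})$.
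\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:TCE}]
Fix a nice couple satisfying (a)--(d) and the conclusion of Lemma~\ref{l:bad} with $\gamma = \delta\chiinf/4$.
Fix $c_0 \in \mathcal{C}$ and a conformal map~$\iota$ from~$\D$ onto~$\hV^{c_0}$.
Let~$(\phi_a)$ be the inverse branches of the first return map of~$F$ to~$V^{c_0}$, extended to~$\hV^{c_0}$ and written in the coordinate~$\iota$.
They form an IFS generated by~$f$.
By the discussion before Lemma~\ref{l:bad} it is faithful, and it captures exactly those cycles~$\cO$ for which~$S(\cO)$ meets~$V^{c_0}$.
Every non-empty open subset of~$J(f)$ has dimension~$\delta$, so by~(b) the set~$J(F)$ is dense in $J(f) \cap V$.
Together with~(a), this shows that~$\iota(\Lambda)$ contains $J(f) \cap V^{c_0}$.
So the IFS is thick.

Call the components of the domain of~$F^k$ \emph{cylinders of length~$k$}.
Let~$\Sigma_k(t)$ be the sum of~$(\diam W)^t$ over those cylinders~$W$ of length~$k$ for which $F(W), \ldots, F^{k - 1}(W)$ avoid~$V^{c_0}$.
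By~(a), (d) and bounded distortion, the conformal measure of a cylinder~$W$ is comparable to~$(\diam W)^\delta$.
For the same reasons, a definite proportion of each cylinder of length~$k$ enters~$V^{c_0}$ within a bounded number of iterates after the $k$-th.
So~$\Sigma_k(\delta)$ decays exponentially, and almost every point returns to~$V^{c_0}$ infinitely often.
The latter implies that $\sum_{|w| = k} r_w^\delta$ stays between two positive constants, so $\cP(\delta, 0) = 0$.
By~(c) and bounded distortion we have $\Sigma_k(\alpha) \le C^k$.
By H{\"o}lder's inequality there is $t_1 \in (0, \delta)$ with
\begin{equation}\label{e:returns}
\sum_{k \ge 1} \Sigma_k(t_1) < +\infty.
\end{equation}
In particular $\sum_a r_a^{t_1} < +\infty$.
The TCE condition, applied to the cycle of~$\iota(x_a)$, gives $r_a \le K e^{-\chiinf m_a}$.
So~$\cP$ is finite near~$(\delta, 0)$, and the IFS is normalized at this point.

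There are three kinds of cycles in~$J(f)$ that are not captured.
It is enough to show that for each kind the sum of~$|\lambda(\cO)|^{-t}$ is finite for some $t < \delta$.

\partn{Case 1} $S(\cO)$ is not empty and avoids~$V^{c_0}$.
By~\eqref{e:returns} and bounded distortion we can take $t = t_1$.

\partn{Case 2} $\cO$ is bad.
Since $|\lambda(\cO)| \ge e^{\chiinf \#\cO}$, by Lemma~\ref{l:bad} we can take $t = \delta/2$.

\partn{Case 3} $\cO$ is contained in the compact invariant set~$J_0$ of points of~$J(f)$ whose orbit avoids~$V$.
The function~$\ln|f'|$ is continuous on~$J_0$, and its integral against each invariant probability measure is at least~$\chiinf$.
So~$f$ is uniformly expanding on~$J_0$, see~\cite[Proposition~3.1]{IR12}.
If $f^k(J(f) \cap V) = J(f)$, then~$J_0$ is contained in $f^k((J(f) \cap V) \setminus J(F))$, so $\HD(J_0) < \delta$ by~(b).
Take $t \in (\HD(J_0), \delta)$.
The entropy of an ergodic measure on~$J_0$ is the product of its dimension and its Lyapunov exponent~\cite{PU10}.
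So by the variational principle, the pressure of~$-t\ln|f'|$ on~$J_0$ is at most $-(t - \HD(J_0))\chiinf < 0$.
By expansivity there is $\varepsilon > 0$ such that for each~$n$ the fixed points of~$f^n$ in~$J_0$ are $(n, \varepsilon)$-separated.
Hence the sum of~$|(f^n)'|^{-t}$ over these points is exponentially small in~$n$.
This completes the proof of the proposition, and of the Main Theorem.
\end{proof}

\end{document}
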